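\documentclass[11pt]{article}
\usepackage{algorithmic}
\usepackage{algorithm}
\usepackage{amsthm,amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\bX}{{\bf X}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\wht}{\widehat}
\newcommand{\wtd}{\widetilde}
\newcommand{\cI}{{\cal I}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cU}{{\cal U}}

\begin{document}

\begin{center}
{\bf MINIMUM CHANGE-POINT ESTIMATION ERROR\\ IN NEAR-LINEAR TIME}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In a Bayesian change-point model the estimators with the smallest error are functions of the posterior distribution.
The recursions for this posterior take order $T^2$ operations on a sequence of length $T$.
Existing fast methods either give up accuracy or are fast only on favorable data.
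We show that neither compromise is needed.
For normal observations with any intensity function, and for every data set,
the posterior change-point probabilities can be computed with relative error $\epsilon$ in $O(T \log^4 T \log^2(T/\epsilon))$ operations.
Exact posterior samples then cost $O(T)$ expected operations each.
We also solve the penalized least squares segmentation problem exactly in $O(T \log^2 T)$ operations in the worst case.
These bounds do not depend on the number, spacing or sizes of the changes,
and the method extends to one-parameter exponential families.
For $N$ sequences with a common unknown intensity function it gives EM and Gibbs steps whose cost is near-linear in $NT$.
In contrast, the posterior with the intensity function integrated out is NP-hard to approximate.
\end{abstract}

\section{Introduction}

This paper is about the cost of estimating change-points with the least possible error.
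When the change-points are generated by a prior, the best estimator under any loss is read off from the posterior.
Yao (1984) and Barry and Hartigan (1993) studied this posterior for independent segment means.
The recursions that compute it, in the form given by Fearnhead (2006), take order $T^2$ operations on $T$ observations.
So does the filter of Adams and MacKay (2007).
Fearnhead and Liu (2007) and Lai and Xing (2011) reduced the cost by retaining only some of the terms,
which introduces an error that is not controlled on arbitrary data.

Chan (2023) took a different route.
He bounded the probability of locating a change-point with no error, and the expected distance from the change-point.
His fast scan-CUSUM algorithm attains the first bound as $T \rightarrow \infty$ when the intensity is constant and $o(1/\log T)$.
The algorithm uses a profile likelihood in place of the posterior,
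as does his EM procedure for an intensity function shared by several sequences.
This leaves the question of whether the minimum error itself,
for a given $T$ and a given intensity function, can be had at a comparable cost.

The same quadratic cost arises in least squares segmentation.
Dynamic programming finds the best fit with $k$ change-points in $O(kT^2)$ operations (Bellman, 1961; Auger and Lawrence, 1989),
and the best penalized fit in $O(T^2)$ operations (Jackson et al., 2005).
Killick, Fearnhead and Eckley (2012) obtained a linear expected cost by pruning,
under a model in which the number of change-points grows linearly.
Johnson (2013), Rigaill (2015) and Maidstone, Hocking, Rigaill and Fearnhead (2017) developed functional pruning, which is often faster still.
All these algorithms are quadratic in the worst case.
Near-linear bounds are known for monotone data (see Gr{\o}nlund et al., 2017),
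and for approximate fits at a cost polynomial in $k$ and $1/\epsilon$ (Guha, Koudas and Shim, 2006).
We know of no earlier algorithm that computes the exact least squares segmentation,
or the posterior to high precision, in near-linear time on all data.

\subsection{Contributions of this paper}

We give such an algorithm for both problems.
Theorem \ref{thm1} computes the posterior at a cost that is linear in $T$ up to logarithms,
with only a logarithmic dependence on the accuracy, and it samples from the posterior exactly.
The Bayes rules for the no error probability and for the expected distance are therefore available in near-linear time.
Theorem \ref{thm2} lowers the worst-case cost of exact segmentation from $O(T^2)$ to $O(T \log^2 T)$.
Theorem \ref{thm3} extends both results to exponential families,
and Theorem \ref{thm4} shows where tractability ends for multiple sequences.

There are two main ideas.
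The first is a monotonicity property of the pieces of an upper envelope,
which allows $n$ maximizations over $n$ candidates to be done in $O(n \log n)$ operations.
The second is a factorization of each term of the posterior recursion, after scaling by these maxima,
into $O(\log n)$ factors that lie in $[0,1]$ and are shared among many terms.
The factors can then be replaced by piecewise polynomials, whatever the scale of the data.

Several ingredients are borrowed.
Envelopes in the segment mean come from the work on functional pruning,
and the splitting into dyadic blocks is that of Bentley and Saxe (1980).
Our sweep over the envelope resembles the Voronoi algorithm of Fortune (1987).
Passing expansions along a tree is familiar from multipole methods.
The fast Gauss transform of Greengard and Strain (1991) also uses expansions,
but it controls absolute error whereas we need relative error.
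Gupta, Huang, Saha, Xu and Ye (2025) used polynomial approximation near the largest term of an exponential sum,
together with range searching, to save a fractional power of the quadratic cost.
The passage from approximate sums to exact samples by rejection follows Jerrum, Valiant and Vazirani (1986).

\subsection{Layout of the paper}

Section 2 sets up the model and states the main theorem with its consequences for estimation error.
Section 3 describes the algorithm and treats least squares segmentation.
Section 4 deals with exponential families and Section 5 with multiple sequences.
The proofs are in Section 6.
The Appendix shows that the posterior computation remains near-linear in finite precision.

\subsection{Notations}

We write $\#A$ for the size of a set $A$ and ${\bf 1}$ for an indicator.
A quadratic is a polynomial of degree at most 2.
We say that $\wht x$ approximates $x \geq 0$ with relative error $\epsilon$ if $e^{-\epsilon} x \leq \wht x \leq e^{\epsilon} x$.
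An operation is an arithmetic operation, comparison, square root, exponential or logarithm of real numbers,
or the drawing of a uniform random variable.
This is the convention under which the classical recursions cost $O(T^2)$.
Constants in $O(\cdot)$ are absolute except in Theorem \ref{thm3}.

\section{Change-point model and minimum estimation error}

Let $\bX=(X(1),\ldots,X(T))$ with $T \geq 2$, and let $S(t)=X(1)+\cdots+X(t)$ with $S(0)=0$.

\medskip
{\sc Change-point model}.
The indicators $Y(1),\ldots,Y(T-1)$ are independent, with $P(Y(t)=1)=a(t) \in [0,1)$.
The set $\btau=\{t: Y(t)=1\}$ has elements $\tau_1<\cdots<\tau_J$, and we put $\tau_0=0$ and $\tau_{J+1}=T$.
Given $\btau$, each segment $(\tau_j,\tau_{j+1}]$ receives an independent level from ${\rm N}(0,\sigma_{\xi}^2)$.
Each observation is the level of its segment plus independent ${\rm N}(0,\sigma_X^2)$ noise.

This is the model of Yao (1984) with a general intensity function, as used in the experiments of Chan (2023).
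A location with $a(t)=1$ would simply split the problem in two.
We rescale so that $\sigma_X=1$, and write $c=\sigma_{\xi}^{-2}$.

\medskip
{\sc Definitions}.
\begin{enumerate}
\item The odds are $\omega(t)=a(t)/(1-a(t))$ for $0<t<T$, with $\omega(0)=\omega(T)=1$.
The weight of the segment $(s,t]$ is
\begin{align} \label{M}
M(s,t) &= \sqrt{\tfrac{c}{2\pi}} \int \exp \Big( [S(t)-S(s)]\theta-\tfrac{1}{2}(t-s+c)\theta^2 \Big) d\theta \\
&= \sqrt{\tfrac{c}{t-s+c}} \, \exp \Big( \tfrac{[S(t)-S(s)]^2}{2(t-s+c)} \Big). \nonumber
\end{align}

\item The forward and backward sums are given by $U(0)=V(T)=1$ and
\begin{equation} \label{UV}
U(t)=\sum_{s=0}^{t-1} U(s)\omega(s)M(s,t), \qquad V(t)=\sum_{r=t+1}^T M(t,r)\omega(r)V(r).
\end{equation}
With $\phi$ the standard normal density, the likelihood of $\bX$ is $U(T) \prod_t \phi(X(t)) \prod_t (1-a(t))$.
By Bayes' formula,
\begin{equation} \label{post}
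P(\btau|\bX)=\frac{1}{U(T)} \prod_{j=0}^J \omega(\tau_j) M(\tau_j,\tau_{j+1}).
\end{equation}

\item For an interval $I \subset \{1,\ldots,T-1\}$ and $t \in I$, let
$$p_I(t)=P(\btau \cap I=\{t\} | \bX).$$
When $I=\{t\}$ this is $P(Y(t)=1|\bX)$.
\end{enumerate}

\begin{thm} \label{thm1}
Let $0<\epsilon \leq 1$.
Let the data, the intensity function and $c>0$ be arbitrary,
and let $\cI$ be any family of disjoint intervals in $\{1,\ldots,T-1\}$.

\smallskip \noindent
{\rm (a)} The likelihood of $\bX$, and $p_I(t)$ for all $t \in I \in \cI$,
can be computed deterministically with relative error $\epsilon$ in
$$O(T \log^4 T \, \log^2(T/\epsilon))$$
operations.

\smallskip \noindent
{\rm (b)} After $O(T \log^6 T)$ operations of preprocessing,
independent samples whose distribution is exactly {\rm (\ref{post})} can be drawn in $O(T)$ expected operations each.
\end{thm}

Denote the computed values by $\wht p_I(t)$.
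Let $E_I$ be the event that $I$ contains exactly one change-point, and call that change-point $\tau_I$.

\begin{cor} \label{cor1}
{\rm (a)} Suppose that $P(E_I|\bX)>0$.
Let $\wht \tau_{\rm mode}$ and $\wht \tau_{\rm med}$ be a mode and a median of the weights $\wht p_I$.
For every estimator $\wtd \tau$,
\begin{align*}
P(\wht \tau_{\rm mode}=\tau_I \mid \bX,E_I) &\geq e^{-2\epsilon} P(\wtd \tau=\tau_I \mid \bX,E_I), \\
E(|\wht \tau_{\rm med}-\tau_I| \mid \bX,E_I) &\leq e^{2\epsilon} E(|\wtd \tau-\tau_I| \mid \bX,E_I).
\end{align*}
{\rm (b)} Let $\wht{\btau}$ consist of the $k$ locations with the largest $\wht p_{\{t\}}(t)$.
For every estimator $\wtd{\btau}$ that reports $k$ locations,
$$E(\#(\wht{\btau} \cap \btau) \mid \bX) \geq e^{-2\epsilon} E(\#(\wtd{\btau} \cap \btau) \mid \bX).$$
\end{cor}

{\sc Remarks}.
\begin{enumerate}
\item The intervals and the number $k$ may depend on the data.
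Scan-CUSUM first confines a change-point to an interval $I$, and then uses the profile likelihood as a proxy for $p_I$.
Corollary \ref{cor1} makes this last step optimal under both measures of error,
for every $T$ and with no sparsity condition.
Taking $\epsilon$ to be any fixed negative power of $T$ keeps the cost at $O(T \log^6 T)$.

\item The data need not come from the model.
The bounds in Theorem \ref{thm1} hold equally in the presence of trends and outliers.
\end{enumerate}

\section{The envelope algorithm and exact segmentation}

The integrand in (\ref{M}) is a product of a function of $(s,\theta)$ and a function of $(t,\theta)$.
This suggests the following subproblem.

\medskip
{\sc Definitions}.
\begin{enumerate}
\item A block of size $n$ consists of at most $n$ quadratics $f_i$, called sources,
and at most $n$ quadratics $g_j$, called targets, such that every $f_i+g_j$ is strictly concave.
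Blocks with no sources or no targets are ignored.

\item The block maxima and block sums are
$$\Phi_j=\max_i \max_{\theta} [f_i(\theta)+g_j(\theta)], \qquad
Z_j=\sum_i \int e^{f_i(\theta)+g_j(\theta)} d\theta.$$
\end{enumerate}

\begin{lem} \label{lem1}
All the $\Phi_j$, with an index $i$ attaining each, can be found in $O(n \log 2n)$ operations.
\end{lem}

\begin{lem} \label{lem2}
Suppose that $0<\kappa \leq -(f_i+g_j)'' \leq R \kappa$ for all $i$ and $j$, and let $0<\delta \leq 1$.
Approximations $\wht Z_j$ to all the $Z_j$, with relative error $\delta$,
can be found in $O(n \log^3(2n) \log^2(2nR/\delta))$ operations.
\end{lem}

{\sc Algorithm}.
The algorithm computes approximations $\wht U(t)$ to $U(t)$ from left to right.
Its sources and targets are
\begin{equation} \label{fg}
f_s(\theta)=\log[\wht U(s)\omega(s)]-S(s)\theta+\tfrac{1}{2}s\theta^2, \quad
g_r(\theta)=S(r)\theta-\tfrac{1}{2}(r+c)\theta^2.
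\end{equation}
Sources with $\omega(s)=0$ are left out.

\begin{algorithm}[h]
\caption{Envelope algorithm}
\begin{algorithmic}
\STATE Input: $0<\delta \leq 1$
\STATE Initialization: $\wht U(0)=1$, and $\wht U(r)=0$ for $1 \leq r \leq T$
\STATE For $t=1,\ldots,T$:
\STATE \hspace{0.3cm} $n(t)=$ the largest power of 2 that divides $t$
\STATE \hspace{0.3cm} Take the sources $f_s$ with $t-n(t) \leq s<t$
\STATE \hspace{0.3cm} Take the targets $g_r$ with $t \leq r<t+n(t)$ and $r \leq T$
\STATE \hspace{0.3cm} Compute the $\wht Z_r$ of this block by Lemma \ref{lem2}
\STATE \hspace{0.3cm} Add $\sqrt{c/(2\pi)} \, \wht Z_r$ to $\wht U(r)$ for each target $r$
\STATE Output: $\wht U(0),\ldots,\wht U(T)$
\end{algorithmic}
\end{algorithm}

The same scheme with maxima in place of sums solves the least squares problem.
Let ${\rm RSS}(\btau)$ be the residual sum of squares when each segment of $\btau$ is fitted by its sample mean.

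\begin{thm} \label{thm2}
For any data and any real penalties $\lambda(1),\ldots,\lambda(T-1)$, an exact minimizer of
$${\rm RSS}(\btau)+\sum_{t \in \btau} \lambda(t)$$
can be found in $O(T \log^2 T)$ operations.
The algorithm can be run on-line, so that the minimum for the first $t \geq 2$ observations is known after $O(t \log^2 t)$ operations in total.
An exact minimizer of ${\rm RSS}(\btau)$ subject to $\#\btau=k$, for $1 \leq k<T$, can be found in $O(kT\log^2 T)$ operations.
\end{thm}

{\sc Remarks}.
The algorithm of Theorem \ref{thm2} needs only envelopes of parabolas, a heap and a search tree.
That of Theorem \ref{thm1} needs the whole sequence in advance, and it works with polynomials of high degree in extended precision.
Our results are complexity bounds, and we make no claim about running times at practical sample sizes.

\section{Extension to exponential families}

{\sc Model}.
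Given the level $\theta$ of its segment, an observation has density $e^{\theta x-A(\theta)}$ with respect to a fixed measure.
The levels are i.i.d.\ from a prior $\nu$ on a compact interval $\Theta$, with a density bounded away from zero.
The function $A$ is strictly convex and continuously differentiable on $\Theta$.
Formulas (\ref{UV}) and (\ref{post}) then hold with
$$M(s,t)=\int e^{[S(t)-S(s)]\theta-(t-s)A(\theta)} \nu(d\theta).$$
This covers changes in a Poisson mean, a Bernoulli probability or a normal variance, and it does not require a conjugate prior.

\medskip
{\sc Definitions}.
A curve is a function $\alpha+\beta\theta+\gamma A(\theta)$ on $\Theta$.
In this section each of the following one-dimensional tasks also counts as one operation.
\begin{enumerate}
\item Evaluating a curve, finding its zeros, or maximizing it over an interval.
\item Finding the zeros of $x \mapsto \max_{\theta \in K'}[g(\theta)+x\theta]-\max_{\theta \in K}[f(\theta)+x\theta]$,
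for curves $f,g$ and intervals $K,K'$ with $K$ to the left of $K'$.
This function is monotone.
\item Evaluating $M(s,t)$, or $\int_K \theta^k A(\theta)^l \nu(d\theta)$ for an interval $K$.
\end{enumerate}

\begin{thm} \label{thm3}
Let $B=1+\max_t |X(t)|$.
In this model Theorem {\rm \ref{thm1}} holds with a cost of $T \log^{O(1)}(TB/\epsilon)$ in part {\rm (a)},
and a preprocessing cost of $T \log^{O(1)}(TB)$ in part {\rm (b)},
up to constant factors that depend on $A$ and $\nu$.
Theorem {\rm \ref{thm2}} holds as stated, with ${\rm RSS}$ replaced by the negative log-likelihood minimized over levels in $\Theta$.
\end{thm}

\section{Estimation with multiple sequences}

{\sc Model and notations}.
Given the intensity function, the sequences $\bX^1,\ldots,\bX^N$ are independent and each follows the model of Section 2.
Their change-point indicators are $Y^n(t)$.
The intensity function is common to all sequences and is unknown.

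\medskip
{\sc Estimation procedures}.
\begin{enumerate}
\item If the intensity function is treated as a parameter, the EM update for the full likelihood is
$$a_{\rm new}(t)=\tfrac{1}{N} \sum_{n=1}^N P(Y^n(t)=1|\bX^n),$$
with probabilities computed under the current intensities.
By Theorem \ref{thm1}(a) an update with relative error $\epsilon$ takes $O(NT \log^4 T \log^2(T/\epsilon))$ operations.
Unlike the profile likelihood update of Chan (2023), it includes changes that are too weak to be detected in their own sequence.

\item If the $a(t)$ are i.i.d.\ from a prior $G$, as in Fan and Mackey (2017) and Chan (2023),
a Gibbs sampler can alternate between the change-points and the intensities.
For a Beta prior the intensity step is conjugate,
so by Theorem \ref{thm1}(b) an exact sweep takes $O(NT \log^6 T)$ expected operations.
An exact sweep of the collapsed sampler of Fan and Mackey takes $O(NT^2+N^2T)$.
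\end{enumerate}

These are bounds on the cost of one iteration.
The next theorem shows that Theorem \ref{thm1} has no analogue for the posterior with the intensities integrated out,
unless P$=$NP.

\begin{thm} \label{thm4}
Let $\sigma_X=\sigma_{\xi}=1$, and let $G$ put mass $\rho$ at $a_0$ and mass $1-\rho$ at $0$.
Suppose that an algorithm takes integer data and rationals $a_0,\rho \in (0,1)$ written in binary,
and returns every $P(Y^n(t)=1|\bX^1,\ldots,\bX^N)$ to within $\pm\frac{1}{10}$ in polynomial time.
Then ${\rm P}={\rm NP}$.
\end{thm}

The proof uses specially constructed data and exponentially small $a_0$ and $\rho$.
It says nothing about data drawn from the model.

\section{Proofs}

The envelope of a finite family of functions is their pointwise maximum.
Its pieces are the maximal closed intervals, of positive length, on which it coincides with one member of the family.
We use the following standard fact, see Chapter 1 of Sharir and Agarwal (1995).

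\begin{lem} \label{lem3}
Suppose that any two of $n$ continuous functions on an interval are either identical or equal at no more than two points.
Then their envelope has at most $2n-1$ pieces.
\end{lem}

Two envelopes of quadratics can be merged in one pass through their pieces.
Hence if $n$ quadratics are placed at the leaves of a balanced binary tree,
the envelopes of all subtrees can be found in $O(n \log 2n)$ operations.

\subsection{Proof of Lemma \ref{lem1}}

Let $f_*=\max_i f_i$, with pieces $K_1,K_2,\ldots$ from left to right.
Apart from an additive constant, $g_j(\theta)=x_j\theta-\frac{1}{2}u_j\theta^2$.
Let $\cU$ be the sorted set of the $u_j$.
For $u \in \cU$ and real $x$ define
$$H_k(u,x)=\max_{\theta \in K_k} [f_*(\theta)+x\theta-\tfrac{1}{2}u\theta^2].$$
We have to maximize $H_k(u_j,x_j)$ over $k$ for each $j$.
The source that forms the maximizing piece then attains $\Phi_j$.

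On $K_k$ the bracket is a strictly concave quadratic, so it has a unique maximizer $\theta_k(u,x) \in K_k$.
The function $H_k(u,\cdot)$ consists of at most three quadratic parts, and its derivative is $\theta_k(u,x)$.
Therefore
\begin{equation} \label{mono}
H_l(u,x)-H_k(u,x) \mbox{ is non-decreasing in $x$ whenever } k<l.
\end{equation}

For $k<l<m$ say that $l$ is {\it visible} between $k$ and $m$ at $u$ if
\begin{equation} \label{vis}
H_l(u,x)>\max(H_k(u,x),H_m(u,x)) \mbox{ for some } x.
\end{equation}
This can be tested in $O(1)$ operations.

\medskip
{\sc Visibility at $u$ implies visibility at every $u'>u$}.
Take $x$ as in (\ref{vis}), and put $\theta_0=\theta_l(u,x)$ and $x'=x+(u'-u)\theta_0$.
Then
\begin{equation} \label{shift}
x'\theta-\tfrac{1}{2}u'\theta^2=x\theta-\tfrac{1}{2}u\theta^2+C-\tfrac{1}{2}(u'-u)(\theta-\theta_0)^2,
\end{equation}
where $C$ does not depend on $\theta$.
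In passing from $(u,x)$ to $(u',x')$ the value of $H_l$ increases by exactly $C$, while $H_k$ and $H_m$ increase by at most $C$.
So (\ref{vis}) holds at $(u',x')$.

\medskip
{\sc The sweep}.
We keep an ordered list of pieces, initially all of them, and go through $\cU$ in decreasing order.
At the value $u$ we delete, one at a time, any interior member of the list that is not visible at $u$ between its current neighbors.
We stop when no such member is left.
A deleted piece is also invisible between those neighbors at every smaller value.
The deletion therefore does not change the maximum of $H_k(u'',x)$ over the list, for any $x$ and any $u'' \leq u$ in $\cU$.
By induction the maximum over the list at $u$ equals the maximum over all pieces.

To find the deletions, give each consecutive triple a key,
namely the largest value in $\cU$ at which its middle member is not visible, or $-\infty$ if there is none.
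By the monotonicity just proved, the key can be found by bisection,
and the middle member is invisible at $u$ exactly when the key is at least $u$.
We store the keys in a heap, and the list in a balanced search tree with links between neighbors.
A deletion removes at most three triples and creates at most two.
There are fewer than $2n$ deletions by Lemma \ref{lem3}, so the sweep takes $O(n \log 2n)$ operations.

\medskip
{\sc The targets}.
Let $k_1<k_2<\cdots$ be the list after the deletions at $u$, and let $D_i(x)=H_{k_{i+1}}(u,x)-H_{k_i}(u,x)$.
If $k_{i+1}$ is an interior member then it is visible, so $D_i(x_0)>0>D_{i+1}(x_0)$ for some $x_0$.
By (\ref{mono}), $D_i(x) \leq 0$ implies $x<x_0$, and this implies $D_{i+1}(x)<0$.

Hence for each $x$ the maximum over the list is attained at the first $k_i$ with $D_i(x) \leq 0$,
or at the last member if there is no such $i$.
Binary search finds it in $O(\log 2n)$ operations.
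We do this with $x=x_j$ for every $j$ such that $u_j=u$. $\square$

\subsection{Proof of Lemma \ref{lem2}}

Compute the $\Phi_j$ by Lemma \ref{lem1} and replace $g_j$ by $g_j-\Phi_j$.
This divides $Z_j$ by a known number.
Now $f_i+g_j \leq 0$ everywhere for all $i$ and $j$, and for each $j$ some $f_i+g_j$ has maximum 0.
Consequently
\begin{equation} \label{Zlow}
Z_j \geq \sqrt{2\pi/(R\kappa)}.
\end{equation}

\subsubsection{Factorization}

Place the sources at the leaves of one binary tree and the targets at the leaves of another,
both of height at most $\lceil \log_2 n \rceil$.
For a node $v$ let $|v|$ be the number of leaves of its subtree, $h(v)$ the height of that subtree, and $v^+$ its parent.
Let $f_v$, or $g_v$ in the target tree, be the envelope of those leaves.
Write $f_*$ and $g_*$ for the envelopes at the two roots.

For the non-root nodes $v$ of the source tree and $w$ of the target tree define the gaps
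$$d_v=f_{v^+}-f_v, \qquad d_w=g_{w^+}-g_w, \qquad d_*=-(f_*+g_*).$$
They are all non-negative, the last one because of the normalization.
Let $[i]$ be the set of nodes on the path from leaf $i$ to its root, with the root excluded.
The gaps telescope, so
\begin{equation} \label{factor}
e^{f_i+g_j}=e^{-d_*} \prod_{v \in [i]} e^{-d_v} \prod_{w \in [j]} e^{-d_w}.
\end{equation}
There are at most $D=2\lceil \log_2 n \rceil+1$ factors, each with values in $[0,1]$.

Let $L=\lceil 2\log(26n^2D\sqrt{R}/\delta) \rceil$, and for $z \geq 0$ let
$$\psi(z)={\bf 1}_{\{z \leq L\}} \sum_{k=0}^{4L-1} \frac{(-z)^k}{k!}.$$
On $[0,L]$ the Taylor remainder is at most $L^{4L}/(4L)! \leq (e/4)^{4L} \leq e^{-L}$.
Hence
\begin{equation} \label{taylor}
|\psi(z)-e^{-z}| \leq e^{-L} \mbox{ for all } z \geq 0.
\end{equation}
Write $\psi_v(\theta)=\psi(d_v(\theta))$, and similarly $\psi_w$ and $\psi_*$.
Our approximation is
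\begin{equation} \label{Zhat}
\wht Z_j=\sum_i \int \psi_* \prod_{v \in [i]} \psi_v \prod_{w \in [j]} \psi_w \, d\theta.
\end{equation}

\subsubsection{Error of the approximation}

By Lemma \ref{lem3} the line splits into at most $4n$ intervals, on each of which $d_*$ equals some $-(f_i+g_j)$.
That quadratic is non-negative on the whole line, so it is at least $\frac{\kappa}{2}(\theta-\theta_0)^2$, where $\theta_0$ is its minimizer.
It follows that the set $\Omega=\{\theta: d_*(\theta) \leq L\}$ is bounded and has measure at most $8n\sqrt{2L/\kappa}$.
It also follows that
\begin{equation} \label{out}
\int_{\Omega^c} e^{-d_*} d\theta \leq e^{-L/2} \int e^{-d_*/2} d\theta \leq 4n\sqrt{4\pi/\kappa} \, e^{-L/2}.
\end{equation}

By (\ref{taylor}) the integrand in (\ref{Zhat}) differs from (\ref{factor}) by at most $(1+e^{-L})^D-1 \leq 2De^{-L}$.
Outside $\Omega$ the integrand vanishes and (\ref{factor}) is at most $e^{-d_*}$.
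We sum over $i$, and use (\ref{out}) and $\sqrt{2L}\,e^{-L/2} \leq 1$, to get
$$|\wht Z_j-Z_j| \leq \frac{n^2}{\sqrt{\kappa}} \Big( 16D\sqrt{2L}\,e^{-L}+15e^{-L/2} \Big)
\leq \frac{31n^2De^{-L/2}}{\sqrt{\kappa}}.$$
By (\ref{Zlow}) and the choice of $L$,
$$|\wht Z_j/Z_j-1| \leq 13n^2D\sqrt{R}\,e^{-L/2} \leq \delta/2.$$
Hence $\wht Z_j$ has relative error $\delta$.

\subsubsection{Exact evaluation of (\ref{Zhat})}

By Lemma \ref{lem3} the gap $d_v$ is quadratic on each of $O(|v^+|)$ intervals.
The condition $d_v \leq L$ cuts each of them at no more than two points.
So $\psi_v$ is a piecewise polynomial of degree less than $8L$ with $O(|v^+|)$ breakpoints,
and each of its polynomials is found in $O(L^2)$ operations.
The same holds for $\psi_w$, and for $\psi_*$ with $O(n)$ breakpoints.

For a node $v$ of either tree, let $\cP_v$ be the partition of the line by the breakpoints of $\psi_{v'}$ for all proper descendants $v'$ of $v$.
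For a leaf it is the trivial partition.
Each generation below $v$ contributes $O(|v|)$ breakpoints, so $\cP_v$ has $O(|v|D)$ cells.
It refines the partitions of the children of $v$, and it is obtained from them by merging sorted lists.
Altogether these partitions have $O(nD^2)$ cells.

\medskip
{\sc Upward pass on the source tree}.
Put $G_v=1$ at the leaves, and
$$G_v=\sum_{v' \text{ a child of } v} \psi_{v'} G_{v'}$$
at the other nodes.
On each cell of $\cP_v$ this is a polynomial of degree at most $8Lh(v)$, and it is found in $O(L^2D)$ operations.
At the root we obtain $G_*=\sum_i \prod_{v \in [i]} \psi_v$.

\medskip
{\sc Downward pass on the target tree}.
Let $\Gamma_w=\psi_* G_*$ when $w$ is the root, and $\Gamma_w=\psi_w \Gamma_{w^+}$ otherwise.
Then $\wht Z_j=\int \Gamma_j \, d\theta$.
The functions $\Gamma_w$ have too many breakpoints to be stored for all $w$, so we store only the moments
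$$m_w(K,k)=\int_K \theta^k \Gamma_w(\theta) \, d\theta, \qquad K \in \cP_w, \quad 0 \leq k \leq 8Lh(w).$$
They are finite because $\psi_*$ has bounded support.

At the root we integrate polynomials of degree $O(LD)$ over the common refinement of the two root partitions and the intervals of $\psi_*$.
There are $O(nD)$ cells and each takes $O(L^2D^2)$ operations.

Now let $w$ be any other node.
On each cell $K' \in \cP_{w^+}$ the function $\psi_w$ is a single polynomial $\sum_{l<8L} \alpha_l(K')\theta^l$.
Therefore
$$m_w(K,k)=\sum_{K' \in \cP_{w^+}: K' \subset K} \ \sum_{l<8L} \alpha_l(K') \, m_{w^+}(K',k+l).$$
The moments on the right are available because $k+l \leq 8Lh(w^+)$.
The cost is $O(L^2D)$ for each cell of $\cP_{w^+}$.
At leaf $j$ the only moment is $\wht Z_j$.

Both passes take $O(nD^3L^2)$ operations, which is the stated bound. $\square$

\subsection{Proof of Theorem \ref{thm1} and Corollary \ref{cor1}}

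{\sc The forward sums}.
Run the envelope algorithm with $\delta=\epsilon/(2T)$.
A pair $0 \leq s<r \leq T$ occurs as source and target at exactly one step $t$.
Indeed $n(t)$ has to be the place value of the highest binary digit in which $s$ and $r$ differ,
and $t$ has to be $r$ with all lower digits set to zero.
A step with target $r$ has $t \leq r$.
So $\wht U(r)$ is final after step $r$, before it is used in a source.

For the quadratics (\ref{fg}) we have $-(f_s+g_r)''=r-s+c$, so Lemma \ref{lem2} applies with $\kappa=1+c$ and $R=T$.
By (\ref{M}),
\begin{equation} \label{step}
\wht U(r)=e^{\delta_r} \sum_{s<r} \wht U(s)\omega(s)M(s,r) \mbox{ for some } |\delta_r| \leq \delta.
\end{equation}
All terms are non-negative, so by induction $\wht U(r)$ approximates $U(r)$ with relative error $r\delta$.
Since $\sum_{t \leq T} n(t)=O(T \log T)$, the cost is $O(T \log^4 T \log^2(T/\epsilon))$.
This gives the likelihood.
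The same algorithm on the reversed sequence gives $V(t)$ with relative error $(T-t)\delta$.

\medskip
{\sc Proof of} (a).
Summing (\ref{post}) over the segmentations with $\btau \cap I=\{t\}$ gives
\begin{equation} \label{pI}
p_I(t)=\frac{\omega(t)}{U(T)} \Big( \sum_{s<\min I} U(s)\omega(s)M(s,t) \Big) \Big( \sum_{r>\max I} M(t,r)\omega(r)V(r) \Big).
\end{equation}
Split $[0,\min I)$ into $O(\log T)$ dyadic intervals, that is, intervals of the form $[k2^l,(k+1)2^l)$.
For each dyadic interval in $[0,T)$ form one block.
Its sources are the $f_s$ with $s$ in that interval,
and its targets are the $g_t$ for all $t \in I \in \cI$ whose splitting uses that interval.
These blocks have $O(T\log T)$ sources and targets in total, so Lemma \ref{lem2} evaluates them within the cost above.

This gives the first sum in (\ref{pI}) with relative error $t\delta$.
By symmetry we get the second with relative error $(T-t)\delta$.
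The relative error of $\wht p_I(t)$ is therefore $2T\delta=\epsilon$.

\medskip
{\sc Proof of} (b).
Take $\epsilon=1$, and for $s<r$ let
$$\pi(s|r)=e^{-(r-s)\delta} \, \wht U(s)\omega(s)M(s,r)/\wht U(r).$$
By (\ref{step}), $\sum_{s<r} \pi(s|r) \leq 1$.
An attempt starts at $r=T$.
It moves from $r$ to $s$ with probability $\pi(s|r)$, and fails with the remaining probability.
It succeeds when it reaches 0.

The probability that it succeeds after visiting exactly the points of $\btau$ between 0 and $T$ is a telescoping product,
$$\prod_{j=0}^J \pi(\tau_j|\tau_{j+1})=e^{-T\delta} \, \frac{U(T)}{\wht U(T)} \, P(\btau|\bX).$$
Hence a successful attempt has distribution (\ref{post}), and success has probability at least $e^{-2T\delta}=e^{-1}$.
To make a move we draw a uniform variable and add up $\pi(r-1|r),\pi(r-2|r),\ldots$ until the total exceeds it.
An attempt looks at each $s$ at most once, so it takes $O(T)$ operations.
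We repeat until an attempt succeeds. $\square$

\medskip
{\sc Proof of Corollary \ref{cor1}}.
Up to a common normalizing factor, each criterion is a linear combination of the $p_I(t)$ with non-negative coefficients.
Replacing $p_I$ by $\wht p_I$ multiplies it by a factor between $e^{-\epsilon}$ and $e^{\epsilon}$, for every estimator.
The mode, the median and the $k$ largest values are optimal for the criteria computed from $\wht p_I$. $\square$

\subsection{Proof of Theorem \ref{thm2}}

Let $\lambda(0)=0$, $W(0)=0$ and
$$W(r)=\max_{0 \leq s<r} \Big\{ W(s)-\lambda(s)+\frac{[S(r)-S(s)]^2}{r-s} \Big\}.$$
The minimum of the criterion for the first $r$ observations is $\sum_{t \leq r} X(t)^2-W(r)$,
and a minimizer is recovered by following the maximizing indices backwards.
The expression in braces is the maximum over $\theta$ of $f_s+g_r$, where
$$f_s(\theta)=W(s)-\lambda(s)-2S(s)\theta+s\theta^2, \qquad g_r(\theta)=2S(r)\theta-r\theta^2.$$
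Use the blocks of the envelope algorithm, and let $W(r)$ be the largest $\Phi_r$ among the blocks with target $r$.
By Lemma \ref{lem1} the cost is $O(\sum_{t \leq T} n(t) \log 2n(t))=O(T\log^2 T)$.

For the on-line version, note that the sweep in Section 6.1 uses only the sources and the values $u_r=2r$.
It can be carried out at step $t$ for all $t \leq r<t+n(t)$, without knowing $S(r)$.
We record the deletions and undo them in reverse order as $r$ increases.
The list for $u_r$ is then at hand when $X(r)$ arrives, at the same total cost.

For a fixed number of change-points, set $W_0(0)=0$ and $W_0(s)=-\infty$ for $s>0$.
For $j=1,\ldots,k+1$ set $W_j(0)=-\infty$ and compute
$$W_j(r)=\max_{0 \leq s<r} \Big\{ W_{j-1}(s)+\frac{[S(r)-S(s)]^2}{r-s} \Big\}$$
in the same way, leaving out sources equal to $-\infty$.
Backtracking from $W_{k+1}(T)$ gives the minimizer. $\square$

\subsection{Proof of Theorem \ref{thm3}}

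We replace quadratics by curves.
For the posterior take
$$f_s(\theta)=\log[\wht U(s)\omega(s)]-S(s)\theta+sA(\theta), \qquad g_r(\theta)=S(r)\theta-rA(\theta),$$
and integrate against $\nu$ in place of $\sqrt{c/(2\pi)}\,d\theta$.
For segmentation the constant term of $f_s$ is $W(s)-\lambda(s)$.
Only the three lemmas have to be checked.

Lemma \ref{lem3} applies because $A$ is strictly convex, so that two distinct curves meet at most twice.

In Section 6.1 replace $\frac{1}{2}\theta^2$ by $A(\theta)$.
The argument for (\ref{mono}) is unchanged.
The functions $H_l-H_k$ and $H_m-H_l$ are continuous and non-decreasing in $x$, with limits $\pm\infty$,
so (\ref{vis}) is tested by comparing their zeros.
In (\ref{shift}) take $x'=x+(u'-u)A'(\theta_0)$.
Then $\frac{1}{2}(\theta-\theta_0)^2$ becomes $A(\theta)-A(\theta_0)-A'(\theta_0)(\theta-\theta_0)$,
which is again non-negative and vanishes at $\theta_0$.
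The rest of the proof of Lemma \ref{lem1} is the same.

In Section 6.2 the factors $\psi_v$ become piecewise polynomials in the two variables $\theta$ and $A(\theta)$.
We store the moments of $\theta^k A(\theta)^l$ for $k+l \leq 8Lh(w)$.
The number of cells is as before, and the cost per cell is polynomial in $LD$.
Since $\nu$ is a probability measure, (\ref{taylor}) gives $|\wht Z_j-Z_j| \leq 2nDe^{-L}$ directly.
The normalized function $f_i+g_j$ that has maximum 0 has Lipschitz constant $O(TB)$, and the density of $\nu$ is bounded below.
So $Z_j \geq 1/(CTB)$ for a constant $C$, which replaces (\ref{Zlow}).
Hence $L=\lceil \log(4nDCTB/\delta) \rceil$ gives relative error $\delta$. $\square$

\subsection{Proof of Theorem \ref{thm4}}

We use the algorithm to find a minimum vertex cover of a graph, which is NP-hard (Karp, 1972).
Let the graph have $m$ vertices and $N \geq 1$ edges.
By adding isolated vertices we may assume that $m$ exceeds any given constant.
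Put $T=100m$ and identify the vertices with the locations $50m+1,\ldots,51m$.
There will be one sequence for each edge.

\medskip
{\sc The sequence of an edge}.
Let $\eta(t)=\sqrt{(t+1)(T-t+1)/(T+2)}$.
For an edge $\{u,v\}$ with $u<v$, let $y$ be the linear interpolation of
$$y(0)=0, \quad y(u)=\eta(u), \quad y(v)=\eta(v), \quad y(T)=0.$$
For a segmentation $\btau$ define
$$Q(\btau)=\sum_{j=0}^J \frac{[y(\tau_{j+1})-y(\tau_j)]^2}{\tau_{j+1}-\tau_j+1}-\frac{J}{2}.$$
We claim that
\begin{equation} \label{gap}
Q(\{u\})=Q(\{v\})=\tfrac{1}{2}, \quad \mbox{and} \quad Q(\btau) \leq \tfrac{1}{2}-(T+2)^{-2} \mbox{ for all other } \btau.
\end{equation}

If $J=0$ then $Q=0$.
If $\btau=\{t\}$ then $Q=y(t)^2/\eta(t)^2-\frac{1}{2}$.
The graph of $\sqrt{T+2}\,\eta$ lies on a circle of radius $(T+2)/2$,
so $\eta \leq \sqrt{T+2}$ and $\eta'' \leq -2(T+2)^{-3/2}$.
Since $y \leq \eta$ at the four interpolation points, $\eta(t)-y(t) \geq (T+2)^{-3/2}$ at every other integer $t$.
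This gives (\ref{gap}) for $J=1$.

If $J \geq 2$ then by the Cauchy--Schwarz inequality,
$$Q+1 \leq \sum_{t=1}^T [y(t)-y(t-1)]^2=\frac{\eta(u)^2}{u}+\frac{[\eta(v)-\eta(u)]^2}{v-u}+\frac{\eta(v)^2}{T-v}.$$
The two outer terms are each at most $(T+2)/(4 \cdot 49m) \leq 0.53$.
The middle term is less than $0.01$, because $(\eta')^2 \leq 1/(T+2)$ on $[u,v]$.
Hence $Q \leq 0.07$, and (\ref{gap}) is proved.

\medskip
{\sc The posterior}.
Let $B=(NT)^{10}$.
The data of each edge are chosen so that their partial sums $S(t)$ are integers within 1 of $By(t)$.
Let $\rho=2^{-B^{3/2}}$ and $a_0/(1-a_0)=2^{-k}$, where $k$ is an integer within 1 of $B^2/(4\log 2)$.
This input can be written down in polynomial time.

A configuration consists of the set $H=\{t: a(t)=a_0\}$ and segmentations $\btau^1,\ldots,\btau^N \subset H$.
There are at most $2^{(N+1)T}$ configurations.
With $M^n$ and $Q^n$ denoting $M$ and $Q$ for the $n$th edge, the posterior weight of a configuration is proportional to
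$$\Big( \frac{\rho(1-a_0)^N}{1-\rho} \Big)^{\#H} \prod_{n=1}^N \Big( 2^{-k\#\btau^n} \prod_j M^n(\tau_j^n,\tau_{j+1}^n) \Big).$$
By (\ref{M}) with $c=1$, the logarithm of this weight is
\begin{equation} \label{weight}
\tfrac{1}{2}B^2 \sum_{n=1}^N Q^n(\btau^n)-(B^{3/2}\log 2) \, \#H+O(BNT^2).
\end{equation}

Call a configuration good if $H$ is a minimum vertex cover and each $\btau^n$ consists of one endpoint of the $n$th edge.
The first two terms of (\ref{weight}) have the same sum for all good configurations.
For any other configuration that sum is smaller by at least $B^{3/2}\log 2$.
Indeed either $H$ contains a vertex cover and has more than the minimum size,
or by (\ref{gap}) the first term is smaller by at least $\frac{1}{2}B^2(T+2)^{-2} \geq (T+1)B^{3/2}$.
Since $B^{3/2}=B(NT)^5$, the good configurations have posterior probability at least $0.99$ when $m$ is large.

Now take the first edge $\{u,v\}$.
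The posterior probabilities of $Y^1(u)=1$ and $Y^1(v)=1$ add up to at least $0.99$.
The endpoint with the larger computed value therefore has true probability at least $0.495-0.2>0.01$,
so it belongs to some minimum vertex cover.
Select it, delete its edges and repeat.
After at most $m$ rounds we have a minimum vertex cover. $\square$

\appendix

\section{Finite precision}

We show that Theorem \ref{thm1}(a) does not depend on unit-cost real arithmetic.
Suppose that $X(t)$, $a(t)$ and $c$ are integer multiples of $2^{-b}$ of size at most $2^b$.
We claim that the logarithms of the non-zero outputs can be found to within $\pm\epsilon$
in $T(b+\log(T/\epsilon))^{O(1)}$ bit operations on a random access machine.
Let $p$ be an integer that is a large constant multiple of $b+\log(T/\epsilon)$.
Halve $\delta$ and make the following changes.

\begin{enumerate}
\item Store logarithms of sums, rounded to multiples of $2^{-p}$, and round the constant terms in (\ref{fg}) in the same way.
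These numbers have size at most $T2^{O(b)}$, so all coefficients have $O(p)$ bits.
The roundings add $O(2^{-p}\log T)$ to $|\delta_r|$ in (\ref{step}).
Each comparison made in forming envelopes and gaps, and in Section 6.1,
is the sign of an expression of bounded size built from the coefficients by arithmetic and square roots.
It can be decided exactly in time polynomial in $p$.

\item Round $\Phi_j$ up to an integer before subtracting it from $g_j$.
We still have $f_i+g_j \leq 0$.
The bound (\ref{Zlow}) loses a factor of $e$, which is recovered by adding 2 to $L$.

\item Set each of the factors $\psi_v$, $\psi_w$ and $\psi_*$ to zero on those cells of the grid $2^{-p}\mathbb{Z}$ that contain one of its breakpoints.
The factors in one integrand of (\ref{Zhat}) have $O(nD)$ breakpoints between them, and their product is bounded by $e$ in size.
So $\wht Z_j$ changes by $O(n^2D2^{-p})$.
As $Z_j \geq e^{-1}\sqrt{2\pi/(T+c)}$, this and the roundings together contribute a relative error of less than $\delta$.
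\end{enumerate}

All breakpoints are now grid points.
They have size $2^{O(p)}$, being next to roots of quadratics with $O(p)$-bit coefficients.
Every coefficient and moment in Section 6.2.3 is a sum of terms of one form.
Each term is a product of at most $D$ coefficients of the factors,
a power of order $O(LD)$ of a grid point, and the reciprocal of an integer of size $O(LD)$.
The coefficients of the factors are multiples of $1/(2^{4Lp}(4L)!)$.
Since $L$ and $D$ are $O(p)$, all these numbers have a common denominator, and numerators, with $p^{O(1)}$ bits.
The two passes can therefore be carried out exactly in integer arithmetic, at a cost of $p^{O(1)}$ bit operations per step.

\begin{thebibliography}{99}
\bibitem{AM07} \textsc{Adams, R.P.} and \textsc{MacKay, D.J.C.} (2007).
Bayesian online changepoint detection. \textit{arXiv:0710.3742}.

\bibitem{AL89} \textsc{Auger, I.E.} and \textsc{Lawrence, C.E.} (1989).
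Algorithms for the optimal identification of segment neighborhoods.
\textit{Bull. Math. Biol.} \textbf{51} 39--54.

\bibitem{BH93} \textsc{Barry, D.} and \textsc{Hartigan, J.A.} (1993).
A Bayesian analysis for change point problems.
\textit{J. Amer. Statist. Assoc.} \textbf{88} 309--319.

\bibitem{Bel61} \textsc{Bellman, R.} (1961).
On the approximation of curves by line segments using dynamic programming.
\textit{Comm. ACM} \textbf{4} 284.

\bibitem{BS80} \textsc{Bentley, J.L.} and \textsc{Saxe, J.B.} (1980).
Decomposable searching problems I: static-to-dynamic transformation.
\textit{J. Algorithms} \textbf{1} 301--358.

\bibitem{Cha23} \textsc{Chan, H.P.} (2023).
Minimizing change-point estimation error. \textit{arXiv:2302.00235}.

\bibitem{FM17} \textsc{Fan, Z.} and \textsc{Mackey, L.} (2017).
Empirical Bayesian analysis of simultaneous changepoints in multiple data sequences.
\textit{Ann. Appl. Statist.} \textbf{11} 2200--2221.

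\bibitem{Fea06} \textsc{Fearnhead, P.} (2006).
Exact and efficient Bayesian inference for multiple changepoint problems.
\textit{Statist. Comput.} \textbf{16} 203--213.

\bibitem{FL07} \textsc{Fearnhead, P.} and \textsc{Liu, Z.} (2007).
On-line inference for multiple changepoint problems.
\textit{J. Roy. Statist. Soc.} B \textbf{69} 589--605.

\bibitem{For87} \textsc{Fortune, S.} (1987).
A sweepline algorithm for Voronoi diagrams.
\textit{Algorithmica} \textbf{2} 153--174.

\bibitem{GS91} \textsc{Greengard, L.} and \textsc{Strain, J.} (1991).
The fast Gauss transform.
\textit{SIAM J. Sci. Statist. Comput.} \textbf{12} 79--94.

\bibitem{Gro17} \textsc{Gr{\o}nlund, A., Larsen, K.G., Mathiasen, A., Nielsen, J.S., Schneider, S.} and \textsc{Song, M.} (2017).
Fast exact $k$-means, $k$-medians and Bregman divergence clustering in 1D. \textit{arXiv:1701.07204}.

\bibitem{GKS06} \textsc{Guha, S., Koudas, N.} and \textsc{Shim, K.} (2006).
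Approximation and streaming algorithms for histogram construction problems.
\textit{ACM Trans. Database Syst.} \textbf{31} 396--438.

\bibitem{Gup25} \textsc{Gupta, S., Huang, B., Saha, B., Xu, Y.} and \textsc{Ye, C.} (2025).
Subquadratic algorithms and hardness for attention with any temperature. arXiv preprint.

\bibitem{Jac05} \textsc{Jackson, B., Scargle, J.D.} et al. (2005).
An algorithm for optimal partitioning of data on an interval.
\textit{IEEE Signal Process. Lett.} \textbf{12} 105--108.

\bibitem{JVV86} \textsc{Jerrum, M.R., Valiant, L.G.} and \textsc{Vazirani, V.V.} (1986).
Random generation of combinatorial structures from a uniform distribution.
\textit{Theoret. Comput. Sci.} \textbf{43} 169--188.

\bibitem{Joh13} \textsc{Johnson, N.A.} (2013).
A dynamic programming algorithm for the fused lasso and $L_0$-segmentation.
\textit{J. Comput. Graph. Statist.} \textbf{22} 246--260.

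\bibitem{Kar72} \textsc{Karp, R.M.} (1972).
Reducibility among combinatorial problems.
In \textit{Complexity of Computer Computations} 85--103. Plenum, New York.

\bibitem{KFE12} \textsc{Killick, R., Fearnhead, P.} and \textsc{Eckley, I.A.} (2012).
Optimal detection of changepoints with a linear computational cost.
\textit{J. Amer. Statist. Assoc.} \textbf{107} 1590--1598.

\bibitem{LX11} \textsc{Lai, T.L.} and \textsc{Xing, H.} (2011).
A simple Bayesian approach to multiple change-points.
\textit{Statist. Sinica} \textbf{21} 539--569.

\bibitem{MHRF17} \textsc{Maidstone, R., Hocking, T., Rigaill, G.} and \textsc{Fearnhead, P.} (2017).
On optimal multiple changepoint algorithms for large data.
\textit{Statist. Comput.} \textbf{27} 519--533.

\bibitem{Rig15} \textsc{Rigaill, G.} (2015).
A pruned dynamic programming algorithm to recover the best segmentations with 1 to $K_{\max}$ change-points.
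\textit{J. Soc. Fr. Statist.} \textbf{156} 180--205.

\bibitem{SA95} \textsc{Sharir, M.} and \textsc{Agarwal, P.K.} (1995).
\textit{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge Univ. Press.

\bibitem{Yao84} \textsc{Yao, Y.C.} (1984).
Estimation of a noisy discrete-time step function: Bayes and empirical Bayes approaches.
\textit{Ann. Statist.} \textbf{12} 1434--1447.
\end{thebibliography}
\end{document}
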